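\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\corank}{corank}

\begin{document}

\title{The Hasse principle for intersections of two cubics in 29 variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth complete intersection of two cubic hypersurfaces in $\PP^{n-1}_\Q$ satisfies the Hasse principle and weak approximation once $n\ge 29$. The proof combines a form of van der Corput differencing that keeps both forms small with measure estimates for the lattices attached to a pencil of quadrics.
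\end{abstract}
\maketitle

\section{Introduction}

Let $X\subset\PP^{n-1}_\Q$ be a complete intersection of $R$ hypersurfaces of the same degree. Write $\sigma$ for the dimension of its singular locus, with $\sigma=-1$ if $X$ is smooth. Birch \cite{Bi} proved the Hasse principle for the smooth locus of $X$ when $n-\sigma$ is large. For two cubic forms his theorem needs at least $49$ variables. Rydin Myerson \cite{RM18,RM19} obtained the range $n\ge 25R$ for smooth systems of cubics, which gains nothing when $R=2$. The best published result for a smooth pair of cubics is that of Northey and Vishe \cite{NV}, who reached $n\ge39$ by averaged van der Corput differencing and a Kloosterman refinement.

More is known for neighbouring problems. Br\"udern and Wooley \cite{BW} treat smooth systems of diagonal cubics in $6R+1$ variables. Kim and Yeon \cite{KY} have recently treated smooth systems of quadrics in $4R+1$ variables, and Arala, Bernert and Glas \cite{ABG} a cubic and a quadric in $26$. With no geometric or local hypothesis, Dietmann and Wooley \cite{DW} show that two cubic forms in $121$ variables have a common non-trivial rational zero.

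From now on $X$ is defined by a pair $F=(F_1,F_2)$ of cubic forms in $\Z[x_1,\dots,x_n]$. Our main result saves ten variables over \cite{NV}.

\begin{theorem}\label{main}
Let $X\subset\PP^{n-1}_\Q$ be a complete intersection of two cubic hypersurfaces with $n-\sigma\ge30$. Then the smooth locus of $X$ satisfies the Hasse principle and weak approximation. In particular, both hold for smooth $X$ when $n\ge29$.
\end{theorem}

Square-root cancellation on the minor arcs would give $n\ge13$, and we fall well short of that. Section \ref{limit} explains why our estimates do not reach $n=28$.

Theorem \ref{main} follows from an asymptotic formula. For a real weight $\omega\in C_c^\infty(\R^n)$, an integer $q_0\ge1$ and $a_0\in\Z^n$, put
\[
\mathcal N(P)=\sum_{\substack{x\equiv a_0\bmod q_0\\ F(x)=0}}\omega(x/P).
\]

\begin{theorem}\label{count}
Suppose that $n-\sigma\ge30$. There is a set $\Pi\subset\C^n$, the union of the cone over the singular locus of $X$ and finitely many proper linear subspaces, with the following property. If the support of $\omega$ avoids $\Pi$, then
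\[
\mathcal N(P)=\mathfrak S\mathfrak J P^{n-6}+O(P^{n-6-\delta_0})
\]
for some $\delta_0>0$. Here $\mathfrak S$ is the absolutely convergent singular series and $\mathfrak J$ is the weighted real density.
\end{theorem}

The proof uses the circle method, with three main ingredients.

The first concerns the differencing step. With shifts of length $H$, the averaged van der Corput method of Heath-Brown \cite{HB07}, in the two-dimensional form of \cite{NV}, gains a factor $H/P$ on the minor arcs. We keep the condition $F(x)\ll HP^2$ on both sides of Cauchy's inequality and gain $(H/P)^2$. This is a real analogue of the way Heath-Brown \cite{HB94} and Marmon \cite{Ma} retain a congruence condition in their upper bounds.

As a result, the differenced sums are quadratic sums perturbed by a small cubic phase. The second ingredient bounds these sums in terms of the successive minima of a symplectic lattice (Proposition \ref{twist}). In one variable, sums of this kind are the subject of Sargos's third derivative test \cite{Sa}.

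The third ingredient shows that these minima are rarely small. Suppose that most of them are at most $Y$, where their typical size is $Z$. The method of Eskin, Margulis and Mozes \cite{EMM}, which Kim and Yeon \cite{KY} applied to systems of quadrics, bounds the measure of such frequencies by about $(Y/Z)^4$. We prove the uniform version that we need by a short argument modulo a prime. We then improve the bound to $(Y/Z)^6$ unless the short vectors are explained by a rational point (Proposition \ref{six}). This is a repulsion argument in the spirit of \cite{RM18}, applied to all the points $(\beta+a)/p$ as both $a$ and the prime $p$ vary.

\subsection*{Conventions}
The small number $\ve>0$ may change from line to line. Implied constants may depend on $F,\omega,q_0$ and $\ve$. We write $e(t)=e^{2\pi it}$ and $t_+=\max(t,0)$. We use the Euclidean norm over $\R$ and the supremum norm over $\Q_p$, where singular values are the absolute values of elementary divisors. A subspace of $K^d\times K^d$ is \emph{isotropic} if the form $\eta\cdot\zeta'-\eta'\cdot\zeta$ vanishes on it.

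We use Minkowski's second theorem, reduced bases and Mahler's transference theorem freely (see \cite{Ca}), along with two other standard facts. A variety of dimension $d$ and bounded degree has $O(T^d)$ points in a cube of side $T\ge1$, over $\Z$ or modulo a prime $p\gg T$. If a bounded number of integer polynomials of bounded degree and height $P^{O(1)}$ have no common complex zero, then they have a common zero over $\overline\FF_p$ for only $O(\log P)$ primes $p$, by the effective Nullstellensatz.

\section{Background on pencils of Hessians}

Throughout the paper $N=29$. Since $n-\sigma\ge30$, Bertini's theorem gives a rational $\PP^{N-1}$ meeting $X$ in a smooth complete intersection. After a change of variables in $\mathrm{GL}_n(\Z)$, it is $x_{N+1}=\dots=x_n=0$. We regard vectors of length $N$ as vectors of length $n$ by appending zeros.

For $b=(b_1,b_2)$ put $F_b=b\cdot F$, and let $F_b^\circ$ be its restriction to the first $N$ variables. Let $M_b(x)$ be the $N\times N$ Hessian of $F_b$ in these variables, evaluated at $x$. It is bilinear in $b$ and $x$, and for $y$ of length $N$ we have
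\begin{equation}\label{polar}
y^tM_b(x)y=2x\cdot\nabla F_b(y).
\end{equation}

Work over $\C$, or over $\overline\FF_p$ with $p$ large, and let $b\ne0$. A singular point $y$ of the hypersurface $F_b^\circ=0$ has $F(y)\ne0$. The singular locus therefore misses a hypersurface, and so is finite. Over $\C$, Bertini's theorem shows that only finitely many of these hypersurfaces are singular. For each of their singular points $y$, the equations $x\cdot\nabla F_1(y)=x\cdot\nabla F_2(y)=0$ define a proper subspace of $\C^n$, by Euler's identity. We let $\Pi$ be the union of these subspaces, the origin, and the cone over the singular locus of $X$.

\begin{lemma}\label{geom}
Let $b\neq0$, let $U$ be a subspace of $N$-space, and let $h$ range over $N$-space. Put $\iota=0$ if $F_b^\circ$ is non-singular and $\iota=1$ otherwise.
\begin{enumerate}
\item The map $h\mapsto M_b(h)|_U$ has rank at least $\dim U-\iota$.
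\item For any symmetric form $S$ on $U$, the set of $h$ with $\corank(S+M_b(h)|_U)\ge j$ has codimension at least $j-\iota$.
\item Over $\C$, if $x\notin\Pi$, then $(h,b')\mapsto(M_b(h)+M_{b'}(x))|_U$ has rank at least $\dim U$.
\end{enumerate}
\end{lemma}

\begin{proof}
An $r$-dimensional space of quadratic forms on $U$ has a common zero locus of dimension at least $\dim U-r$. By \eqref{polar}, this locus has dimension at most $\iota$ in (1), and is the origin in (3).

Part (2) is Davenport's tangent space argument \cite{Da}. Take a general point of a component of the set, and let $U'$ be the radical of the form there. The corank is locally constant on the component. Differentiating a Schur complement shows that every tangent vector $h'$ has $M_b(h')|_{U'}=0$. Now apply (1) to $U'$.
\end{proof}

We say that a pencil $(A_b)$ of symmetric matrices has \emph{type $\kappa$} if, over the algebraic closure, some $A_b$ has corank at most $\kappa$ and every $A_b$ with $b\ne0$ has corank at most $\kappa+1$. Apply Lemma \ref{geom}(2) to the one-parameter family of non-singular $F_b^\circ$ and to the finitely many singular ones. For $0\le\kappa<N$ this gives
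\begin{equation}\label{type}
\#\{h\in\Z^N:|h|\le H,\ (M_b(h))\text{ is not of type }\kappa\}\ll H^{N-\kappa-1}.
\end{equation}

We also need a metric form of Lemma \ref{geom}(2). For real Hessians an estimate of this kind is due to Rydin Myerson \cite{RM19}.

\begin{lemma}\label{cover}
Let $K$ be $\R$ or a fixed $\Q_p$, and let $\iota\in\{0,1\}$. Let $\mathcal D$ be a compact set of linear maps $D$ from $K^d$ to symmetric $N\times N$ matrices, such that $u\mapsto D(u)|_U$ has rank at least $\dim U-\iota$ for every subspace $U$. Let $A(u)$ be a symmetric matrix of polynomials of degree at most $2$ with bounded coefficients, whose differential lies in $\mathcal D$ throughout the unit cube. Let $L\subset K^{2N}$ be isotropic of dimension $k$, and let $s_1(u)\le\dots\le s_k(u)$ be the singular values of
\[
\mathcal L_u:L\to K^N,\qquad(\eta,\zeta)\mapsto\zeta+A(u)\eta .
\]
For $0<t_0\le t_1\le\dots\le t_k\le1$, let $\mathcal S$ be the set of $u$ in the unit cube with $\max(s_i(u),t_0)\asymp t_i$ for all $i$. Then $\mathcal S$ is covered by $O(t_0^{-d}\prod_{i>\iota}t_i)$ balls of radius $t_0$, uniformly in $A$ and $L$.
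\end{lemma}

\begin{proof}
Put $t_{k+1}=1$. It suffices to show, for $1\le j\le k$, that the part of $\mathcal S$ in a ball of radius $t_{j+1}$ is covered by $O((t_{j+1}/t_j)^{d-j+\iota})$ balls of radius $t_j$. Fix a small constant $c$. We may assume that $t_j\le ct_{j+1}$, and that the ball has radius $ct_{j+1}$ and centre $u_0\in\mathcal S$.

For each $u\in\mathcal S$ in the ball, choose a $j$-dimensional $L_u\subset L$ on which $\mathcal L_u$ has norm $O(t_j)$. Then $\mathcal L_{u_0}$ has norm $O(ct_{j+1})$ on $L_u$, so $L_u$ is within $O(c)$ of $L_{u_0}$. On these spaces $|\zeta|\ll|\eta|$. Let $U$ be the projection of $L_{u_0}$ to the $\eta$ coordinates. By compactness there is a subspace $V\subset K^d$ of dimension $j-\iota$ such that $dA_{u_0}(v)|_U$ has norm $\gg|v|$ for $v\in V$.

For unit vectors $(\eta,\zeta)\in L_u$ and $(\eta',\zeta')\in L_{u'}$, isotropy gives
\[
\eta^t(A(u)-A(u'))\eta'=\eta'\cdot\mathcal L_u(\eta,\zeta)-\eta\cdot\mathcal L_{u'}(\eta',\zeta')\ll t_j .
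\]
Hence $dA_{u_0}(u-u')|_U\ll t_j+c|u-u'|$. If $u-u'$ is within $O(t_j)$ of $V$, it follows that $u-u'\ll t_j$. Cutting the ball into tubes of width $t_j$ parallel to $V$ finishes the proof.
\end{proof}

When $K=\R$ and $\iota=0$, summing over dyadic $t_i$ gives
\begin{equation}\label{int}
\int\prod_{i\le k}\max(s_i(u),t_0)^{-1}\,du\ll(\log(2/t_0))^N .
\end{equation}

Finally we measure how degenerate a pencil is at all places together. Let $h\in\Z^N$ with $|h|\le H$, and let $4\le j\le N$. Consider pairs $(q,t)$, where $q\ge1$ is an integer and $t\ge1$ is a power of $2$. Call such a pair \emph{admissible} if both of the following hold:
\begin{itemize}
\item for some $b\in\Z^2$ with $(b,q)=1$, at least $j$ elementary divisors of $M_b(h)$ are divisible by $q$;
\item either $t=1$, or for some real unit vector $b$ at least $j$ singular values of $M_b(h)$ are at most $H/t$.
\end{itemize}
Let $D_j(h)\in[1,\infty]$ be the supremum of $qt$ over admissible pairs.

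\begin{lemma}\label{depth}
\begin{enumerate}
\item For fixed $q$ and $b$ with $(b,q)=1$, there are $O(q^{N-j+1+\ve})$ classes $h\bmod q$ for which $q$ divides at least $j$ elementary divisors of $M_b(h)$.
\item For $1\le D\le H$, there are $O(H^{N+\ve}D^{3-j})$ vectors $|h|\le H$ with $D_j(h)\ge D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The count is multiplicative in $q$. For a fixed prime $p$ and $q=p^k$, Lemma \ref{cover} with $\iota=1$ and $L=\{\zeta=0\}$ bounds it by $O_p(k^Nq^{N-j+1})$.

For large $p$ we reveal one digit at a time. Given $h$ and $k\ge0$, diagonalise $M_b(h)$ over $\Z_p$. Let $U$ be spanned by the basis vectors whose diagonal entry is divisible by $p^k$. A Schur complement shows that the number of elementary divisors of $M_b(h+p^kh')$ divisible by $p^{k+1}$ is the corank modulo $p$ of
\begin{equation}\label{digit}
\bigl(p^{-k}M_b(h)+M_b(h')\bigr)|_U .
\end{equation}
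By Lemma \ref{geom}(2), each digit has at most $Cp^{N-j+1}$ values, with $C$ independent of $p$. We use this bound when $p^\ve\ge C$, and the previous one for the remaining primes.

(2) Fix $(q,t)$ with $qt\le H$, and put $T=H/qt$. Up to units there are $O(q^{1+\ve})$ choices of $b\bmod q$. The real vector $b$ may be taken from a net of $O(t)$ points. By (1) and the real case of Lemma \ref{cover}, the $h$ for which $(q,t)$ is admissible lie in $O((qt)^{N-j+2+\ve})$ \emph{cells}. Here a cell is a class modulo $q$ within a cube of side $H/t$, together with a choice of $b\bmod q$. It has $O(T^N)$ points. Summing over $D\le qt\le H$ gives $O(H^{N+\ve}D^{3-j})$.

Every remaining $h$ has an admissible pair with product greater than $H$. It therefore has an admissible pair $(q,t)$ with $qt\le H$, such that $(q,2t)$ or $(qp,t)$ is admissible with product greater than $H$, for some prime $p$. We claim that each cell contains $O(H^\ve T^{N-j+3})$ such $h$. The total is then $O(H^{N-j+3+\ve})$, as required. The claim is trivial if $T\ll1$, so we may suppose that $(qp,t)$ is admissible with $p>T$ large.

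Suppose first that $p^k\|q$ with $k\ge1$, and write $h=h_0+qh'$. Up to scaling, $b$ has a one-parameter family of lifts modulo $p^{k+1}$, and the lift $b+p^kb'$ adds $M_{b'}(h_0)|_U$ to \eqref{digit}. So $h'$ lies modulo $p$ on a variety of bounded degree and dimension at most $N-j+2$. This gives $O(T^{N-j+2})$ points for each $p\mid q$.

For $p\nmid q$ we use Ekedahl's sieve \cite{Ek}. The cone $W$ of those $h$ with $\corank M_b(h)\ge j$ for some $b\ne0$ has dimension at most $d=N-j+2$. Apply Noether normalisation. After a fixed unimodular change of coordinates, there are integer polynomials $f_i(h_1,\dots,h_d,h_i)$ for $i>d$, with non-zero constant leading coefficient in $h_i$, which vanish on $W$. They also vanish on the corresponding cone modulo every large prime.

Fix $h_1,\dots,h_d$, in $O(T^d)$ ways. Only $O(1)$ points make every $f_i$ vanish. Otherwise let $i$ be least with $f_i\ne0$. There are $O(T)$ choices for $h_{d+1},\dots,h_i$, and then $O(\log H)$ choices for $p\mid f_i$. Since $p>T$ and $p\nmid q$, each later coordinate has $O(1)$ values. This proves the claim.
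\end{proof}

\section{Initial setup}

By a partition of unity, we may assume that $\omega$ is supported in a small neighbourhood of a real zero of $F$ outside $\Pi$. In this neighbourhood $\nabla F_1$ and $\nabla F_2$ are independent. Put
\[
H=P^\theta,\qquad \Delta=1/100,
\]
where $\theta$ will be slightly larger than $8/25$. Fix a real $\chi\in C_c^\infty(\R^2)$ with $\chi(0)=1$. Then $\mathcal N(P)=\int_{[0,1]^2}S(\alpha)\,d\alpha$, where
\[
S(\alpha)=\sum_{x\equiv a_0\bmod q_0}\omega\Big(\frac xP\Big)\chi\Big(\frac{F(x)}{HP^2}\Big)e(\alpha\cdot F(x)).
\]
The major arcs $\mathfrak M$ consist of the $\alpha$ modulo $1$ with $|\alpha-a/q|\le P^\Delta/(HP^2)$ for some $q\le P^\Delta$ and $a\in\Z^2$. The minor arcs $\mathfrak m$ are their complement. Theorem \ref{count} follows from the next two results, which are proved in Sections \ref{major} and \ref{minor} respectively.

\begin{lemma}\label{majlem}
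For $1/4\le\theta\le1/2$ we have $\int_{\mathfrak M}S(\alpha)\,d\alpha=\mathfrak S\mathfrak JP^{n-6}+O(P^{n-6-\Delta/3})$.
\end{lemma}

\begin{proposition}\label{minprop}
If $\theta>8/25$ is close enough to $8/25$, then $\int_{\mathfrak m}|S(\alpha)|\,d\alpha\ll P^{n-6-\delta_0}$ for some $\delta_0>0$.
\end{proposition}

\section{Van der Corput differencing}

For $h\in\Z^N$ and $\alpha,\beta\in\R^2$ put
\[
T_h(\alpha,\beta)=P^{-n}\sum_{x\in\Z^n}\omega\Big(\frac{x+h}P\Big)\omega\Big(\frac xP\Big)e\bigl(\alpha\cdot(F(x+h)-F(x))+\beta\cdot F(x/P)\bigr).
\]

\begin{lemma}\label{vdc}
For every fixed $K>0$,
\[
|S(\alpha)|^2\ll P^{2n}\Big(\frac HP\Big)^4H^{-N}\sum_{|h|\le H}\int_{\R^2}\int_{\R^2}\frac{|T_h(\alpha+z/(HP^2),\beta)|}{(1+|z|+|\beta|H/P)^K}\,dz\,d\beta .
\]
\end{lemma}

\begin{proof}
Detect the congruence by additive characters. It suffices to bound $\sum_{x\in\Z^n}f(x)$, where $f$ is the summand of $S(\alpha)$ times a linear phase. Average over the shifts $x\mapsto x+h$ with $h\in\Z^N$ and $|h|\le H/2$. If $f(x+h)\ne0$ for some such $h$, then $F(x)\ll HP^2$ and $x/P$ is near the support of $\omega$. There are $O(P^{n-2}H^2)$ such $x$, because the gradients are independent. Cauchy's inequality gives
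\[
\Big|\sum_xf(x)\Big|^2\ll P^{n-2}H^{2-N}\sum_{|h|\le H}\Big|\sum_xf(x+h)\overline{f(x)}\Big| .
\]
The linear phase now contributes only a constant factor. Write the two factors $\chi$ as Fourier integrals in $z$ and $z'$, and substitute $\beta=(z+z')P/H$. The Jacobian supplies a second factor $(H/P)^2$.
\end{proof}

\section{Exponential sums: reduction to lattices}

\subsection{The lattice of a quadratic form}
For a real symmetric $d\times d$ matrix $A$ and $Z\ge1$, let $\Lambda(A,Z)$ be $\Z^d\times\Z^d$ with the norm
\[
\|(y,w)\|^2=|y|^2+Z^4|Ay-w|^2 .
\]
Its successive minima satisfy $1\le\lambda_1\le\dots\le\lambda_{2d}$. The map $(y,w)\mapsto(y/Z,Z(Ay-w))$ preserves the alternating form up to sign. Hence the vectors of norm less than $Z$ span an isotropic subspace, and transference gives $\lambda_d\ll Z\ll\lambda_{d+1}$. For $1\le Y\le Z$ we therefore have
\begin{equation}\label{psi}
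\psi(A,Z;Y):=Y^{-d}\#\{v\in\Lambda(A,Z):\|v\|\le Y\}\asymp\prod_{i\le d}\min(\lambda_i,Y)^{-1}.
\end{equation}

If $E$ is a $d\times d'$ integer matrix of rank $d'$ with bounded entries, then
\begin{equation}\label{restrict}
\psi(A,Z;Y)\ll\psi(E^tAE,Z;Y).
\end{equation}
Indeed, each $y$ counted on the left occurs with $O(1)$ vectors $w$, and these $y$ lie in $O(Y^{d-d'})$ cosets of $E\Z^{d'}$. A difference $(Ey',w)$ of two vectors from the same coset gives a vector $(y',E^tw)$ of norm $O(Y)$.

\subsection{An iteration lemma}
The next lemma is a form of the argument of Eskin, Margulis and Mozes \cite{EMM}. Let $\Lambda_0,\dots,\Lambda_J$ be a random sequence of finite index subgroups of $\Z^d$, each with its own Euclidean norm. For a rational subspace $L$, let $\cov_i(L)$ be the covolume of $L\cap\Lambda_i$, with $\cov_i(0)=1$. Let $\ell(L)$ be either the constant $1$ or the function $(\dim L+1)/4$, and put
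\[
f_i=\max_L\cov_i(L)^{-1/\ell(L)} .
\]
When $\ell=1$, the quantity $f_i$ is comparable with the number of points of $\Lambda_i$ in the unit ball.

\begin{lemma}\label{emm}
There is a constant $C=C(d)$ with the following property. Let $T\ge2$, and suppose that $T^{-1}\le\cov_{i+1}(L)/\cov_i(L)\le T$ for all $i$ and $L$. Suppose also that, conditionally on the first $i$ steps,
\[
\EE\bigl(\cov_{i+1}(L)/\cov_i(L)\bigr)^{-1/\ell(L)}\le K
\]
whenever $L$ is spanned by vectors of $\Lambda_i$ of norm at most $T^C$. Then $\EE f_J\le T^C((d+1)K)^J\,\EE f_0$.
\end{lemma}

\begin{proof}
Put $W=T^{9(d+1)}$ and $g_i(L)=(W^{(\dim L)^2}/\cov_i(L))^{1/\ell(L)}$. Let $g_i=\max_Lg_i(L)$, so that $1\le f_i\le g_i\le T^{O(1)}f_i$. Call $L$ \emph{competitive} if $g_i(L)\ge T^{-8}g_i$. A subspace attaining $g_{i+1}$ is competitive, since $1/\ell\le4$.

If $L\ne L'$ have the same dimension, then the inequality
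\[
\cov_i(L\cap L')\cov_i(L+L')\le\cov_i(L)\cov_i(L')
\]
gives $g_i(L)g_i(L')\le W^{-2/\ell(L)}g_i^2\le T^{-18}g_i^2$. So at most one subspace of each dimension is competitive.

Let $L\ne0$ be competitive, and let $L'$ be spanned by all but the last of its successive minimal vectors. The last minimum is $\asymp\cov_i(L)/\cov_i(L')\le T^{O(1)}g_i^{\ell(L')-\ell(L)}\le T^{O(1)}$. Thus the hypothesis applies to $L$. The conditional expectation of $g_{i+1}$ is therefore at most $(d+1)Kg_i$, and the lemma follows.
\end{proof}

\subsection{Quadratic sums with a cubic perturbation}

\begin{proposition}\label{twist}
Let $1\le B\le P$, $Z=PB^{-1/2}$ and $A=M_\alpha(h)$. Then
\[
B^{-2}\int_{B\le1+|\beta|\le2B}|T_h(\alpha,\beta)|\,d\beta\ll P^\ve B^{-N/4}\psi(A,Z;PB^{-2/3})^{1/4}\psi(A,Z;P/B)^{1/4}.
\]
\end{proposition}

\begin{proof}
Put $P_1=PB^{-1/3}$, $Y=PB^{-2/3}$ and $\beta=Bb$. Let $\nu(t)$ be the number of vectors of norm at most $t$ in $\Lambda(A,Z)$. We fix $x_{N+1},\dots,x_n$ and estimate $P^{-N}$ times the sum over $x_1,\dots,x_N$.

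\emph{Step 1: short sums.} Average over the translates of a bump function of width $P_1$ in the first $N$ variables. Call the centre $Pc$, where only $c_1,\dots,c_N$ vary. This expresses our sum as an integral of $P_1^{-N}\Theta(u)$ over $c$, where $u=(c,b)$. The factor $e(\beta\cdot F((x-Pc)/P))$ is smooth on the scale $P_1$ and can be put into the weight. So $\Theta(u)$ is a quadratic exponential sum with a weight $\Phi((x-Pc)/P_1)$, where $\Phi$ has bounded support and bounded derivatives. The Hessian of the phase and its gradient at $Pc$ are
\[
A(u)=A+BP^{-2}M_b(c),\qquad g=g_0+PAc+BP^{-1}\nabla F_b(c).
\]
Here $g_0$ is independent of $u$, and in linear expressions we use only the first $N$ coordinates of $c$ and $\nabla F_b(c)$. Squaring and applying Poisson summation gives
\begin{equation}\label{square}
|\Theta(u)|^2=P_1^N\sum_{(y,w)\in\Z^{2N}}e\bigl(y\cdot g-Pw\cdot c+\tfrac12w\cdot y\bigr)\,\Phi^*\bigl(y/P_1,\,P_1(A(u)y-w)\bigr),
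\end{equation}
where $\Phi^*(\eta,\zeta)=\int\Phi(t+\eta/2)\overline{\Phi(t-\eta/2)}e(\zeta\cdot t)\,dt$ is a Schwartz function, uniformly in all parameters. Hence $|\Theta(u)|^2\ll P_1^N\nu_u$, where $\nu_u$ counts the $(y,w)$ with $|y|\le P_1$ and $|A(u)y-w|\le1/P_1$.

This proves the proposition for bounded $B$. For large $B$ we may take $u$ to be uniformly distributed in one of boundedly many small cubes, on which $c$ stays away from $\Pi$ and $|b|\asymp1$. By Lemma \ref{geom}(3), Lemma \ref{cover} applies with $\iota=0$ to $M(u):=M_b(c)$.

\emph{Step 2: the mean of $\nu_u$.} We claim that
\begin{equation}\label{mean}
\EE\,\nu_u\ll P^\ve\nu(Y).
\end{equation}
Take an integer $E\asymp P^\ve$, and let $J$ be maximal with $E^J\le B^{1/3}$. Divide each side of the cube into $E^i$ equal parts, and let $u_i$ be the centre of the subcube containing $u$. Give $\Z^{2N}$ the norm $\|(y,w)\|_i=|(\eta,\zeta)|$, where
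\[
\eta=y/(E^iY),\qquad\zeta=P_1(A(u_i)y-w).
\]
With $\ell=1$ we have $f_0\asymp\nu(Y)$ and $\nu_u\ll E^{O(1)}f_J$. Since $P_1YB=P^2$,
\[
\|(y,w)\|_{i+1}\asymp E^{-1}|(\eta,\zeta)|+\bigl|\zeta+E^i(M(u)-M(u_i))\eta\bigr| .
\]
Thus we may take $T=E^{2N+1}$ in Lemma \ref{emm}. For isotropic $L$, the ratio $\cov_{i+1}(L)/\cov_i(L)$ is $\asymp\prod_j\max(s_j,1/E)$, where the $s_j$ are the singular values of Lemma \ref{cover} for the family $E^i(M(u)-M(u_i))$ on the rescaled subcube. By \eqref{int}, the reciprocal of this ratio has conditional mean $O((\log P)^N)$.

Multiply all the norms by $2T^C$. This changes each $f_i$ by a factor $E^{O(1)}$, and makes every subspace spanned by vectors of norm at most $T^C$ isotropic. Since $J\ll1/\ve$, Lemma \ref{emm} gives \eqref{mean}.

\emph{Step 3: most short sums are negligible.} Let $v_i=(y_i,w_i)$, $i\le k$, be the members of a reduced basis of $\Lambda(A,Z)$ with norm at most $Y/2$. They span an isotropic subspace. Put
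\[
(\eta_i,\zeta_i)=\frac{(y_i,Z^2(Ay_i-w_i))}{\|v_i\|},\qquad\Psi_i(c)=\zeta_i\cdot c+\eta_i\cdot\nabla F_b(c).
\]
The unit vectors $(\eta_i,\zeta_i)$ span a parallelepiped of volume $\gg1$. Adding $2v_i$ to $(y,w)$ in \eqref{square} moves the argument of $\Phi^*$ by $O(\|v_i\|/Y)$. It multiplies the exponential by $e(\vartheta_i)$, where
\[
\vartheta_i=2y_i\cdot g_0+2BP^{-1}\|v_i\|\Psi_i(c).
\]
By repeated summation by parts, $\Theta(u)$ is smaller than any power of $P$ unless each $\vartheta_i$ is within $P^\ve\|v_i\|/Y$ of an integer. Let $\mathcal A$ be the set of $u$ where this happens. On $\mathcal A$, the bounded vector $\Psi(c)=(\Psi_i(c))$ lies in one of
\[
O\Big(P^\ve\prod_{i\le k}\max(1,B\|v_i\|/P)\Big)
\]
cubes of side $t_0=B^{-1/3}$.

Now $\Psi_i(c)-\Psi_i(c')=(c-c')\cdot(\zeta_i+M_b(\frac{c+c'}2)\eta_i)$. Integrating first over $c-c'$ and then using \eqref{int}, we see that the $(c,c',b)$ with $\Psi(c)-\Psi(c')\ll t_0$ have measure $O(P^\ve t_0^k)$. Cauchy's inequality over the cubes and over $b$ gives
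\[
(\meas\mathcal A)^2\ll P^\ve\prod_{i\le k}\frac{\max(P/B,\|v_i\|)}Y\ll P^\ve\frac{\nu(P/B)}{\nu(Y)} .
\]
Combining this with \eqref{mean}, and ignoring a negligible term, we obtain
\[
P_1^{-N}\EE|\Theta(u)|\ll P_1^{-N/2}(\EE\,\nu_u)^{1/2}(\meas\mathcal A)^{1/2}\ll P^\ve P_1^{-N/2}\nu(Y)^{1/4}\nu(P/B)^{1/4}.
\]
This is the required bound, since $Y\cdot P/B=P_1^2/B$.
\end{proof}

\section{Exponential sums: the successive minima}

In this section we fix $1\le Z\le P$ and $h\in\Z^N$ with $|h|\le H$. We write $A_b=M_b(h)$ and assume that this pencil has type $\kappa<N$. Let $\lambda_i=\lambda_i(\alpha)$ be the successive minima of $\Lambda(A_\alpha,Z)$.

\subsection{Pointwise bounds}
Put
\[
Q(\alpha)=\min_{q\ge1,\ a\in\Z^2}q\max(1,HZ^2|\alpha-a/q|).
\]
Dirichlet's theorem and a direct count give
\begin{equation}\label{Q}
Q(\alpha)\ll(HZ^2)^{2/3},\qquad\meas\{\alpha\in[0,1]^2:Q(\alpha)\le Q\}\ll Q^3(HZ^2)^{-2}.
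\end{equation}

\begin{lemma}\label{threshold}
We have $\lambda_{\kappa+1}\lambda_{\kappa+2}\gg Q(\alpha)/H^2$. Moreover there is a $\gamma\in\Q^2$ such that $w=A_\gamma y$ for every $(y,w)$ of norm at most $cZ^2/Q(\alpha)$, where $c>0$ is a constant.
\end{lemma}

\begin{proof}
Give $\Z^2\times\Z$ the norm $\max(|s|,HZ^2|\alpha\cdot s-t|)$, and let $\mu_1,\mu_2,\mu_3$ be the successive minima. Their product is $\asymp HZ^2$. The shortest dual vector is a form $a\cdot s-qt$ with $q\ne0$, and its norm is $\asymp Q(\alpha)/(HZ^2)$. Hence $\mu_1\mu_2\asymp Q(\alpha)$.

For $v=(y,w)$, each row of the $N\times3$ matrix $(A_{(1,0)}y,\ A_{(0,1)}y,\ w)$ has norm $O(H\|v\|)$. If all these norms are below $\mu_1$, then $w=0$ and $y$ lies in the common kernel of the pencil. Thus $\lambda_{\kappa+1}\gg\mu_1/H$. If they are below $\mu_2$, then all rows are multiples of the shortest vector $(s,t)$, which has $s\ne0$. In that case $y\in\ker A_{(s_2,-s_1)}$, and $w$ is a fixed linear function of $y$. Thus $\lambda_{\kappa+2}\gg\mu_2/H$. Finally, if $\|v\|\le cZ^2/Q(\alpha)$, then the integer $a\cdot s-qt$ vanishes on every row, and we take $\gamma=a/q$.
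\end{proof}

Vectors that come from a rational point cannot be short unless $h$ is degenerate.

\begin{lemma}\label{rigid}
Let $v_i=(y_i,w_i)$, $i\le k$, be independent vectors of $\Lambda(A_\alpha,Z)$, and let $u$ be the dimension of the span $U$ of the $y_i$. Then $\prod\|v_i\|\ge Z^{2(k-u)}$. Suppose further that there are $\gamma\in\Q^2$ and a rational subspace $U'$ of dimension $u'$ orthogonal to every $w_i-A_\gamma y_i$. If $D_j(h)<\infty$, then
\[
\prod_{i\le k}\|v_i\|\gg Z^{2(k-u)}\bigl(Q(\alpha)/D_j(h)\bigr)^l,\qquad l=(u+u'-N-j+1)_+ .
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be the lattice generated by the $v_i$. Its intersection with $\{y=0\}$ has covolume at least $Z^{2(k-u)}$. Its projection $\mathcal Y$ to the $y$ coordinates has covolume at least $[U\cap\Z^N:\mathcal Y]\ge1$. This proves the first claim.

Let $\pi$ be orthogonal projection to $U'$. On the span of $\Gamma$, the map
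\[
(y,w)\mapsto(y,Z^2\pi(A_\alpha y-w))=(y,Z^2\pi A_{\alpha-\gamma}y)
\]
does not increase norms, and it kills the vectors with $y=0$. Therefore
\[
\prod\|v_i\|\ge\cov\Gamma\ge Z^{2(k-u)}[U\cap\Z^N:\mathcal Y]\prod_i\max(1,s_i),
\]
where the $s_i$ are the singular values of the bilinear form $Z^2A_{\alpha-\gamma}$ on $U\times U'$.

Write $\gamma=b/d$ in lowest terms. Let $q$ be the largest divisor of $d$ dividing $j$ elementary divisors of $A_b$, and let $t$ be maximal with $(q,t)$ admissible. Then $qt\le D_j(h)$. In suitable bases, restricting to $U\times U'$ deletes $2N-u-u'$ rows and columns in total. By interlacing, at least $l$ of the $s_i$ are $\gg HZ^2|\alpha-\gamma|/t$. Likewise, at least $l$ elementary divisors of $A_b$ on $(U\cap\Z^N)\times(U'\cap\Z^N)$ have greatest common divisor with $d$ dividing $q$. Since $y^tA_by'\equiv0\bmod d$ for $y\in\mathcal Y$ and $y'\in U'\cap\Z^N$, the index of $\mathcal Y$ is at least $(d/q)^l$. The lemma follows because $Q(\alpha)\le d\max(1,HZ^2|\alpha-\gamma|)$.
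\end{proof}

\subsection{Averaging over translations}
For a prime $p$ and $a\in\Z^2$, the map
\begin{equation}\label{hecke}
\Lambda(A_{(\beta+a)/p},Z)\to\Lambda(A_\beta,Z'),\qquad(y,w)\mapsto(y,pw-A_ay)
\end{equation}
is an isometric embedding if $Z^2=pZ'^2$, and does not increase norms if $Z^2\ge pZ'^2$. Its image is defined by $w+A_ay\equiv0\bmod p$.

For a fixed smooth pencil and $k=N$, the next estimate follows from the moment bound of Kim and Yeon \cite{KY}. We need it for all $k$, uniformly in the pencil.

\begin{proposition}\label{four}
For $\kappa<k\le N$ and $V\ge1$,
\[
\meas\{\alpha\in[0,1]^2:\lambda_1\cdots\lambda_k\le V\}\ll P^\ve\bigl(V/Z^{k-\kappa}\bigr)^{4/(k-\kappa+1)} .
\]
\end{proposition}

\begin{proof}
We first reduce to type $0$. Restricting a non-zero form of corank $r$ to a hyperplane lowers the corank, unless the hyperplane contains the radical. It raises the corank, by one, only if the hyperplane is also tangent to the quadric. These conditions have codimension $r$ and $r+1$. So if $\kappa\ge1$, then for each $b\neq0$ the hyperplanes on which $A_b$ has corank greater than $\kappa$ have codimension at least $2$. Hence the restricted pencil has type $\kappa-1$ for all hyperplanes outside a proper subvariety of bounded degree. Repeating this, we find an $N\times(N-\kappa)$ integer matrix $E$ with bounded entries such that $A'_b=E^tA_bE$ has type $0$.

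Choose a prime $p\asymp P^\ve$ modulo which $(A'_b)$ has type $0$. Put $Z_i^2=p^{i-J}Z^2$, with $J$ chosen so that $1\le Z_0^2<p$. Let $\alpha_0$ be uniform in $[0,1)^2$. Put $\alpha_{i+1}=(\alpha_i+a_i)/p$, with the $a_i$ independent and uniform in $\{0,\dots,p-1\}^2$. Then $\alpha_J$ is uniform in $[0,1)^2$. Let $\Lambda_i$ be $\Lambda(A'_{\alpha_i},Z_i)$ with its norm divided by $Z_i$. We regard these lattices as nested by means of \eqref{hecke}.

If $L$ has dimension $d$, then $\cov_{i+1}(L)/\cov_i(L)=p^{r(a_i)-d/2}$. Here $r(a)$ is the rank of $(y,w)\mapsto w+A'_ay$ on the reduction $\bar L$ of $L\cap\Lambda_i$ modulo $p$. Take a basis of $\bar L$ consisting of $d_0$ vectors $(0,w)$ and $d-d_0$ vectors $(y,w)$ with independent $y$. Homogenise the images of the latter to $tw+A'_ay$, with $(t:a)\in\PP^2$. On the line $t=0$ the resulting matrix has rank at least
\[
\max(d_0,\ d-d_0-\corank A'_a)\ge(d-\corank A'_a)/2 .
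\]
So the locus where the rank is below $d/2$ is a proper subvariety. The locus where it is below $(d-1)/2$ misses a line, and is therefore finite. With $\ell(L)=(d+1)/4$ and $d\ge1$ we obtain
\[
\EE\,p^{-(r(a_i)-d/2)/\ell(L)}\ll1+p^{-1+2/(d+1)}+p^{-2+2d/(d+1)}\ll1 .
\]
Since $f_0\le p^{O(1)}$, Lemma \ref{emm} gives $\EE f_J\ll P^\ve$.

We may assume that $V\le Z^{k-\kappa}$. Put $Y=(VZ)^{1/(k-\kappa+1)}\in[1,Z]$. If $\lambda_1\cdots\lambda_k\le V$, then $\Lambda(A_\alpha,Z)$ has $\gg Y^k/V=Y^\kappa Z/Y$ vectors of norm at most $Y$. By \eqref{restrict}, $\Lambda(A'_\alpha,Z)$ has $\gg Z/Y$ such vectors. When $\alpha_J=\alpha$, some $L$ therefore has $\cov_J(L)\ll(Y/Z)^{\dim L+1}$, and so $f_J\gg(Z/Y)^4$. Markov's inequality completes the proof.
\end{proof}

\subsection{Averaging over the prime}

\begin{proposition}\label{six}
Let $\kappa+2\le k\le N$ and $j\ge\kappa+2$, with $2k\ge N+j-1$ and $D_j(h)<\infty$. Let $1\le Y_1\le\dots\le Y_k=Y$. Let $\mathcal E$ be the set of $\alpha\in[0,1)^2$ with $Q(\alpha)\ge Q$ and $\lambda_i\le Y_i$ for all $i\le k$. Then either
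\begin{equation}\label{alt}
Y_1\cdots Y_k\gg\min\bigl(Z,Q/D_j(h)\bigr)^{2k-N-j+1},
\end{equation}
or
\[
\meas\mathcal E\ll P^\ve\Big(\frac YZ\Big)^6\Big(\frac{Y_1\cdots Y_{k-1}}{Y^{k-\kappa-1}}\Big)^{4/(k-\kappa)} .
\]
\end{proposition}

\begin{proof}
By Proposition \ref{four} we may assume that $W=Z^2/(8Y^2)\ge P^\ve$. Suppose that \eqref{alt} fails. For $\alpha\in\mathcal E$ choose independent vectors $v_i=(y_i,w_i)$ with $\|v_i\|\le Y_i$. By splitting $\mathcal E$, we may assume that the span of the $y_i$ has a fixed dimension $u$. The first part of Lemma \ref{rigid} and the failure of \eqref{alt} give
\begin{equation}\label{half}
2u>N+\kappa+1 .
\end{equation}

Call a prime $p\in(W,2W]$ \emph{good} for $\alpha$ if, modulo $p$, the pencil has type $\kappa$ and the $y_i$ have rank $u$. All but $O(\log P)$ of these primes are good. For $\beta\in[0,1)^2$, let $r(\beta)$ count the pairs $(p,a)$ with $a\in\{0,\dots,p-1\}^2$ such that $\alpha=(\beta+a)/p$ lies in $\mathcal E$ and $p$ is good for $\alpha$. Then
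\begin{equation}\label{unfold}
\frac{W^3}{\log P}\meas\mathcal E\ll\int r(\beta)\,d\beta .
\end{equation}

We claim that $r(\beta)\ll\log P$. The vectors of norm at most $Y$ in $\Lambda(A_\beta,2Y)$ span an isotropic subspace $L$, which depends only on $\beta$. The lattice $L\cap\Z^{2N}$ has a basis of size $P^{O(1)}$. Let $\mathcal V$ be the locus of $a$ in the affine plane for which $(y,w)\mapsto w+A_ay$ has nullity at least $u$ on this lattice. It is defined over $\Z$ by minors.

If $(p,a)$ is counted by $r(\beta)$, then \eqref{hecke} sends the $v_i$ into $L$, and so $a\in\mathcal V(\FF_p)$. Over a field where the pencil has type $\kappa$, the locus $\mathcal V$ has at most one point. Indeed, the kernels at two distinct points $a,a'$ project injectively to the $y$ coordinates. By isotropy these projections are orthogonal for $A_{a-a'}$, which contradicts \eqref{half}. Thus each $p$ occurs at most once.

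If $\mathcal V(\C)$ is empty, then only $O(\log P)$ primes occur, as claimed. Otherwise it is a single point $a^*$, which must be rational. There is then a rational subspace $U'$ of dimension $u$ with $(y',-A_{a^*}y')\in L$ for all $y'\in U'$. If some pair $(p,a)$ occurs, isotropy gives
\[
y'\cdot(pw_i-A_{a-a^*}y_i)=0\qquad(y'\in U',\ i\le k).
\]
Lemma \ref{rigid} with $\gamma=(a-a^*)/p$ now yields \eqref{alt}, contrary to our assumption. This proves the claim.

If $r(\beta)\ne0$, then the first $k-1$ minima of $\Lambda(A_\beta,2Y)$ are at most $Y_1,\dots,Y_{k-1}$. We bound the measure of such $\beta$ by Proposition \ref{four} and insert the result in \eqref{unfold}.
\end{proof}

\section{Minor arcs estimate}\label{minor}

\subsection{Reduction to an inequality between exponents}
We combine Lemma \ref{vdc} with Proposition \ref{twist}. The ranges $|z|>P^\ve$ and $|\beta|>P^{1+\ve}/H$ are negligible. For the remaining $z$, the shift in $\alpha$ changes the lattice norms by a factor $O(P^\ve)$. Let $B=P^\mu$ run over powers of $2$. Put $Z=P^\xi$ with $\xi=1-\mu/2$, and
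\[
G(r)=\tfrac14\min(r,1-\tfrac23\mu)+\tfrac14\min(r,1-\mu).
\]
By \eqref{psi},
\[
|S(\alpha)|\ll1+P^{n-2+\ve}H^2\sum_{B\le P^{1+\ve}/H}\Big(B^{-21/4}H^{-N}\sum_{|h|\le H}P^{-\sum_{i\le N}G(\log_P\lambda_i)}\Big)^{1/2}.
\]

For each $B$, split $\mathfrak m$ into sets on which $Q(\alpha)\asymp P^\phi$. By \eqref{Q}, such a set has measure $O(P^{-3\delta})$, where
\[
\delta=\tfrac23(2\xi+\theta)-\phi .
\]
Apply Cauchy's inequality on this set. Next sort the $h$ by their least type and by the dyadic sizes of the numbers $\min(D_j(h),H)$. Write $H^NP^{-g}$ for the size of a class. Finally, for each $h$, sort the $\alpha$ by the dyadic sizes $\lambda_i\asymp P^{r_i}$. Let $P^{-\tau}$ be the largest measure of the resulting set as $h$ runs over its class. There are $O(P^\ve)$ cases in all, so
\begin{equation}\label{Omega}
\Big(\int_{\mathfrak m}|S(\alpha)|\,d\alpha\Big)^2\ll1+\max P^{2n-4+4\theta-\Omega+\ve},\qquad\Omega=g+\tfrac{21}4\mu+3\delta+\tau+\sum_{i\le29}G(r_i).
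\end{equation}
We need $\Omega$ to exceed $8+4\theta$ by a fixed amount. This is clear if $\tau>10$.

Let $\kappa$ be the largest integer with $\kappa\theta\le g+2\ve$. If $\kappa\ge29$, then $\Omega\ge29\theta-O(\ve)$, which suffices because $\theta>8/25$. So let $\kappa\le28$. By \eqref{type}, the pencils in the class have type $\kappa$. By Lemma \ref{depth}, they have $D_{\kappa+4}(h)\le H$ if $\kappa\le17$. If $\kappa\le7$, they also have $D_{11}(h)\ll P^{g/8+\ve}$.

Write $R_k=r_1+\dots+r_k$. Up to errors $O(\ve)$, the exponents satisfy the following conditions.
\begin{itemize}
\item[(C0)] We have $0\le\mu\le1-\theta$ and $0\le r_1\le\dots\le r_{29}\le\xi$. Also $g\ge\kappa\theta$, $\phi\ge0$, $\phi+\mu\ge\Delta$ and $\tau\ge3\delta\ge0$.
\item[(C1)] For $\kappa<k\le29$, we have $\tau\ge\frac4{k-\kappa+1}((k-\kappa)\xi-R_k)$.
\item[(C2)] If $\kappa\le17$, then $r_{\kappa+1}+r_{\kappa+2}\ge\phi-2\theta$.
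\item[(C3)] For $j\le k\le29$, we have $R_k\ge(k-j+1)\min(\phi-\theta',2\xi-\phi)$. Here we may take $(j,\theta')=(\kappa+4,\theta)$ if $\kappa\le17$, and also $(j,\theta')=(11,g/8)$ if $\kappa\le7$.
\item[(C4)] If $\kappa\le7$ and $k=\kappa+22$, then
\[
\tau\ge6(\xi-r_k)+\tfrac2{11}(21r_k-R_{k-1})\quad\text{or}\quad R_k\ge(\kappa+12)\min(\xi,\phi-\theta).
\]
\end{itemize}
The inequality $\phi+\mu\ge\Delta$ holds because $\alpha\in\mathfrak m$. Conditions (C1), (C2) and (C4) come from Proposition \ref{four}, Lemma \ref{threshold} and Proposition \ref{six} with $j=\kappa+4$. For (C3), the minima below $cZ^2/Q(\alpha)$ are attained by vectors with $w=A_\gamma y$. We apply Lemma \ref{rigid} to these with $U'=\Q^N$, and use $r_i\ge2\xi-\phi$ for the others.

\begin{lemma}\label{lp}
Let $\theta=8/25$ and $0\le\kappa\le28$. Then {\rm(C0)--(C4)} imply that $\Omega>8+4\theta=9.28$.
\end{lemma}

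The conditions are closed, the variables are bounded and $\Omega$ is continuous. By compactness, Lemma \ref{lp} shows that $\Omega-8-4\theta$ is bounded below by a positive constant when $\theta$ is close to $8/25$ and $\ve$ is small. Together with \eqref{Omega}, this proves Proposition \ref{minprop}.

\subsection{Proof of Lemma \ref{lp}}
Put $m=29-\kappa$ and $\Omega^*=\Omega-9.28$. We have $\mu\le0.68$, $\xi\ge0.66$ and $3\delta=4.64-2\mu-3\phi$. Moreover
\[
\Omega^*\ge-0.32m+5.25\mu+3\delta+\tau+\sum G(r_i).
\]
The function $G$ is concave, and $G(\xi)=\frac12-\frac5{12}\mu$. So for $0\le r\le\xi$,
\begin{equation}\label{chord}
G(r)\ge\Big(\frac12-\frac\mu{6\xi}\Big)r\ge0.328r .
\end{equation}

Suppose that $0\le\nu\le\xi$ and $R_k\ge(k-j+1)\nu$ for all $k\ge j$. Then $\sum\min(r_i,y)\ge(30-j)\min(\nu,y)$ for every $y\ge0$. It follows that
\begin{equation}\label{major1}
\sum\widetilde G(r_i)\ge(30-j)\widetilde G(\nu)
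\end{equation}
for every concave, non-decreasing, piecewise linear $\widetilde G$ on $[0,\xi]$ with $\widetilde G(0)=0$. Since $\tau\ge0$, we may also replace the factor $4/(k-\kappa+1)$ in (C1) by any smaller positive number.

\subsubsection*{Case 1: $m\le11$}
By (C1), $\tau\ge0.325(m\xi-R_{29})$. Then \eqref{chord} gives
\[
\Omega^*\ge0.005m+(5.25-0.1625m)\mu>0 .
\]
From now on $m\ge12$.

\subsubsection*{Case 2: $\phi\le0.65$}
Here $\phi\le\xi\le2\xi-\phi$. We use (C3) and \eqref{major1}. If $\kappa\le7$, take $\theta'=g/8$. If $\kappa\ge8$, take $\theta'=\theta$ and note that $G((\phi-\theta)_+)<\theta$. In both cases
\[
g+\sum G(r_i)\ge8\theta'+16G((\phi-\theta')_+)\ge8\phi-4.05\mu\phi,
\]
by \eqref{chord}. Also $3\delta+\tau\ge6\delta=9.28-4\mu-6\phi$, and $4.05\mu\phi\le1.7\phi+1.01\mu$. Hence $\Omega^*\ge0.3\phi+0.24\mu>0$.

\subsubsection*{Case 3: $\phi\ge0.65$ and $\delta\ge0.1$}
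Use (C1) with $k=29$ and the factor $s=11/(3m)$. Apply \eqref{major1} with $j=\kappa+4$,
\[
\widetilde G(r)=\min(G(r)-sr,\ G(\xi)-s\xi),\qquad\nu=\min(\phi-\theta,\,2\xi-\phi,\,\xi).
\]
Since $(m-3)s\le3.29$, there is an $r\in[\nu,\xi]$ with
\[
\Omega^*\ge-0.32m+3.666+3.416\mu+3\delta+(m-3)G(r)-3.29r .
\]
This is linear in $m$, so it suffices to treat $m=12$ and $m=29$ for all such $r$. For $m=12$ it is at least $-0.174+3\delta>0$, because $G(r)\ge r/2-\mu/6$. For $m=29$ it is at least
\[
-5.614+3.416\mu+3\delta+\min\bigl(9.71r,\ \ 6.5-6.5\mu+3.21r,\ \ 13-10.834\mu-3.29r\bigr).
\]
We have $2\xi-\phi=\frac{34}{75}-\frac\mu3+\delta$, so $0.326\le r\le\xi$. With the second entry of the minimum the total is at least $0.13$, and with the third it is at least $0.46$. For the first entry there are two possibilities. If $\nu=\phi-\theta$, the total is at least $-4.082+6.71\phi>0.27$. Otherwise $r\ge0.553-\mu/3$, and the total is at least $0.05$.

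\subsubsection*{Case 4: $\delta\le0.1$}
Put
\[
\rho=\frac\phi2-\theta=\frac{34}{75}-\frac\mu3-\frac\delta2>0,\qquad l=\min(m,21).
\]
In this case $\phi-\theta\ge\xi$ and $\frac54\rho\le1-\mu$. By (C2), $r_i\ge\rho$ for $i\ge\kappa+2$.

Concavity and a check at $r=\xi$ show that $G(r)-\frac2{11}r\ge\frac7{22}\min(r,\frac54\rho)$ on $[0,\xi]$. Also $\sum_{i\le\kappa+l}\min(r_i,\frac54\rho)\ge l\rho$. This follows from (C2) if $r_{\kappa+2}\le\frac54\rho$, and from $\frac54(l-1)\ge l$ otherwise. Hence
\begin{equation}\label{first}
\sum_{i\le\kappa+l}\bigl(G(r_i)-\tfrac2{11}r_i\bigr)\ge\tfrac7{22}l\rho .
\end{equation}

(a) Suppose that $m\le21$, or that $r_{\kappa+22}\ge1-\frac23\mu$. Then $G(r_i)=G(\xi)$ for $i>\kappa+l$. By \eqref{first} and (C1) with $k=\kappa+l$,
\[
\Omega^*\ge\Omega_1:=5.25\mu+3\delta+l\Big(\frac1{165}-\frac{13\mu}{66}-\frac{7\delta}{44}\Big)+(m-l)\Big(0.18-\frac{5\mu}{12}\Big).
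\]
For $m\le21$ we have $\Omega_1\ge\frac{12}{165}-0.341\delta>0$. For $m=29$ we have $\Omega_1\ge1.567-2.22\mu-0.341\delta>0.02$. The values of $m$ in between follow by linearity.

In the remaining subcases $m\ge22$, and we put $k=\kappa+22$.

(b) Suppose that the first alternative in (C4) holds. By \eqref{first},
\[
\Omega^*\ge-0.32m+5.25\mu+3\delta+\tfrac{147}{22}\rho+6\xi-\tfrac{24}{11}r_k+(m-21)G(r_k).
\]
This is concave in $r_k\in[\rho,\xi]$. At $r_k=\xi$ it equals $\Omega_1>0$. At $r_k=\rho$ it equals $m(\rho/2-0.32)+5.25\mu+3\delta+6(\xi-\rho)$. That is least for $m=29$, where it is at least $0.573-0.584\mu-1.25\delta>0.05$.

(c) Finally suppose that $R_k\ge(\kappa+12)\xi$ and $r_k\le1-\frac23\mu$. Then $r_k\ge R_k/k\ge\frac6{11}\xi$. Put $a=25\mu/96<0.18$. Since $1-\frac23\mu-\rho\ge0.32$, concavity gives $G(r)\ge r/2-a(r-\rho)_+$ for $0\le r\le1-\frac23\mu$. Therefore
\[
\sum_{i\le k}G(r_i)\ge(\tfrac12-a)R_k+21a\rho .
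\]
By (C1), $\tau\ge\frac4{23}(22\xi-R_k)$. The combined coefficient of $R_k$ is positive, and $R_k\ge12\xi$. So
\[
\Omega\ge0.32\kappa+5.25\mu+3\delta+\bigl(\tfrac{178}{23}-12a\bigr)\xi+21a\rho+(7-\kappa)G(\tfrac6{11}\xi).
\]
The right side is least when $\kappa=\delta=0$. It is then concave in $\mu$: the last term is concave, and the coefficient of $\mu^2$ in the others is $-25/96$. It exceeds $9.64$ at $\mu=0$, and it exceeds $9.30$ at $\mu=0.68$. This completes the proof. \qed

\subsection{The limiting case}\label{limit}
With a general $N$ in place of $29$, the term $h=0$ forces $\theta>8/(N-4)$. For $N=28$, take $\theta=1/3$, $\mu=2/3$, $g=\delta=0$ and every $r_i=2/9$. Proposition \ref{six} then gives only $\tau\ge8/3$. The analogue of $\Omega$ is $82/9$, whereas $8+4\theta=84/9$. So our estimates stop at $29$.

\section{Major arcs}\label{major}

Let $\varpi\in C_c^\infty(\R^2)$ be the density of the push-forward of $\omega(x)\,dx$ under $F$. It is smooth because the gradients are independent on the support of $\omega$, and $\mathfrak J=\varpi(0)$. Put
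\[
S_{a,q}=\sum_{x\bmod q}e\bigl(a\cdot F(a_0+q_0x)/q\bigr),\qquad\mathfrak S(Y)=\sum_{q\le Y}\ \sum_{\substack{a\bmod q\\(a,q)=1}}(q_0q)^{-n}S_{a,q},
\]
and let $\mathfrak S=\lim_{Y\to\infty}\mathfrak S(Y)$.

Let $\alpha=a/q+z/(HP^2)$ with $q,|z|\le P^\Delta$. The function
\[
x\mapsto\omega(x/P)\,\chi\bigl(F(x)/(HP^2)\bigr)\,e\bigl(z\cdot F(x)/(HP^2)\bigr)
\]
has gradient $O(P^\Delta/H)$. The $O(q)$-neighbourhood of its support has volume $O(P^{n-2}H^2)$. Splitting into residue classes and replacing sums by integrals, we get
\[
S(\alpha)=(q_0q)^{-n}S_{a,q}P^{n-2}H^2I(z)+O(P^{n-2+2\Delta}H),
\]
where $I(z)=\int\varpi(Ht/P)\chi(t)e(z\cdot t)\,dt$. Uniformly in $P$ we have $I(z)\ll(1+|z|)^{-3}$, and $\int I(z)\,dz=\varpi(0)$. The major arcs are disjoint and have measure $O(P^{5\Delta}(HP^2)^{-2})$. Therefore
\begin{equation}\label{majsum}
\int_{\mathfrak M}S(\alpha)\,d\alpha=P^{n-6}\mathfrak S(P^\Delta)\bigl(\mathfrak J+O(P^{-\Delta})\bigr)+O(P^{n-6+7\Delta}/H).
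\end{equation}

\subsection{Convergence of the singular series}
Put $q'=q/(q,q_0^3)$. Two Weyl differencing steps in the first $N$ variables bound $|q^{-n}S_{a,q}|^4$ by the proportion of pairs $h,y\bmod q'$ with $M_a(h)y\equiv0\bmod q'$.

Given $h$, let $d$ be the largest divisor of $q'$ dividing $15$ elementary divisors of $M_a(h)$. The proportion of $y$ is then at most $(d/q')^{15}$. By Lemma \ref{depth}(1), the proportion of $h$ with a given $d$ is $O(d^{-14+\ve})$. Hence $q^{-n}S_{a,q}\ll q^{-7/2+\ve}$. So $\mathfrak S$ converges absolutely, and $\mathfrak S(Y)=\mathfrak S+O(Y^{-1/2+\ve})$. With \eqref{majsum} this proves Lemma \ref{majlem}, and hence Theorem \ref{count}.

\subsection{Proof of Theorem \ref{main}}
Suppose that $X$ has a smooth point over every completion of $\Q$, and that such points are prescribed at finitely many places. Choose $a_0$ and $q_0$ to approximate primitive representatives of the prescribed $p$-adic points. The series $\mathfrak S$ is an absolutely convergent product of local densities. Each is positive by Hensel's lemma, so $\mathfrak S>0$.

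The variety $X$ is geometrically integral and lies in no hyperplane. Its smooth real points outside $\Pi$ are therefore dense among all its smooth real points. Choose one near the prescribed real point. Take $\omega\ge0$ to be positive at a representative of it, with small support. Then $\mathfrak J>0$, and Theorem \ref{count} gives smooth rational points as close as we wish to the prescribed ones. \qed

\end{document}
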